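\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}
\title{Diffusive relaxation of random lozenge tilings from a non--commutative random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the single--flip Glauber dynamics on lozenge tilings of a hexagon with sides $a,b,c$ has relaxation time of order $(a+b+c)^2$, with absolute constants and no logarithmic correction. This is the order predicted in the physics literature \cite{He,Sp}. For the hexagon of size $L$, the previous upper bound was $L^{2+o(1)}$ \cite{AT}.

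The result extends to all trapezoidal domains. On Gelfand--Tsetlin patterns with any non--constant top row $\la_1\geq\ldots\geq\la_N$, the relaxation time lies between constant multiples of $N^2$ and $(N+\la_1-\la_N)^2$. Following \cite{K}, the proof identifies observables of the surface with the Gelfand--Tsetlin subalgebra of $U(\gl_N)$ and studies them by a non--commutative random walk on the whole algebra.
\end{abstract}

\section{Introduction}
We begin with the physical prediction behind the problem, and with what has been proved about it.

A lozenge tiling can be viewed as a stepped surface made of unit cubes. In the \textit{Glauber dynamics}, or flip dynamics, each cube that can be added or removed is added or removed at rate $1$. This is the motion of an interface in the three--dimensional Ising model at zero temperature. Its generator is also, up to sign, the Hamiltonian of the honeycomb quantum dimer model at the Rokhsar--Kivelson point \cite{RK}. Non--rigorous arguments \cite{He,Sp} suggest that near equilibrium the height fluctuations solve an equation of the form
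$$
\partial_t h=\mathcal{L}h+\eta,
$$
where $\mathcal{L}$ is elliptic of second order and $\eta$ is a white noise. In a domain of size $L$, the \textit{relaxation time} $\trel$, which is the inverse of the spectral gap, should then be of order $L^2$.

The difficult half of this prediction is the upper bound. (For lower bounds in a general setting, see \cite{MSW}.) The drift of the surface is a non--linear function of the heights, and no closed equation for its mean is known. There have been two ways around this obstacle.

The first is to change the dynamics. Luby, Randall and Sinclair \cite{LRS} allowed a whole tower of cubes to move in one step. Wilson \cite{W} found an explicit eigenfunction of that chain and computed its spectral gap on the hexagon. However, towers can have length of order $L$, so returning to single flips costs powers of $L$ \cite{RT}. For general domains, this route bounds the mixing time by $L^4$ up to logarithms \cite{CMST}.

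The second is to trap the surface between barriers that move by mean curvature. Caputo, Martinelli and Toninelli \cite{CMT} bounded the mixing time by $L^2(\log L)^{12}$ for planar boundary conditions. Laslier and Toninelli \cite{LT} obtained $L^{2+o(1)}$ when the limit shape has no frozen regions, and Aggarwal and Toninelli \cite{AT} obtained $L^{2+o(1)}$ for the hexagon, which does have them. These results also bound $\trel$, but each exceeds the predicted order by an unbounded factor.

This paper proves the predicted order. For every hexagon, regardless of its proportions,
$$
\tfrac{1}{27}(a+b+c)^2\leq \trel\leq 4\cdot 10^4\,(a+b+c)^2 .
$$
The upper bound $O(L^2)$ holds for every trapezoid with arbitrary teeth along one side. The teeth need not have a limiting profile, and there may be any number of frozen regions.

The method comes from Kuan's work \cite{K} on the growth model of \cite{BF}. There, observables of a random surface are identified with the Gelfand--Tsetlin subalgebra of $U(\gl_N)$. A non--commutative random walk, in the sense of Biane \cite{B}, matches the surface along certain paths, and it remains computable where the classical formulas stop. We use this idea for a reversible dynamics. Our Markov operators come from the adjoint action, whereas those of \cite{K} come from the coproduct.

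The paper proceeds as follows. First we construct a non--commutative random walk whose $n$--th step is conjugation by a random element of $U(n)$. It splits an observable into orthogonal increments. Theorem \ref{Walk} shows that only the part of each increment in the adjoint representation can relax slowly, and writes this part as a sum of commutators with the generators $E_{k+1,k}$. The operators in these commutators lie outside the Gelfand--Tsetlin subalgebra.

Next we restrict to that subalgebra. There the walk resamples the bottom rows of the surface, and a commutator with $E_{k,k+1}$ is a weighted gradient along single flips; see Proposition \ref{Restriction}. The weights can be as large as $L^2$. Proposition \ref{Key} shows that they are much smaller when averaged against an element of the adjoint representation, uniformly in the boundary condition. The main result, Theorem \ref{Main}, follows from this.

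Several other ingredients are borrowed. Decomposing the variance level by level is the martingale method of Lu and Yau \cite{LY}. Spherical harmonics enter as they do in the study of Kac's walk \cite{CCL}. The summation by parts in Theorem \ref{Walk}(2) is a non--commutative relative of the discrete heat equation in \cite{W}. Proposition \ref{Traces}(2) uses the Jucys--Murphy relation, as in \cite{OV}.

\section{Preliminaries}
This section fixes notation and collects standard facts. See \cite{M} for Gelfand--Tsetlin bases.

For operators between finite--dimensional Hilbert spaces, $\langle A,B\rangle=\Tr(A^*B)$, and $\Vert A\Vert$ always denotes the corresponding Hilbert--Schmidt norm. The inner product of two arrays of operators is the sum of the inner products of their entries.

\subsection{Representation Theory}
Irreducible representations $V_\mu$ of $U(k)$ are indexed by signatures, which are sequences of integers $\mu=(\mu_1\geq\ldots\geq\mu_k)$. Write $d_\mu=\dim V_\mu$ and $\vert\mu\vert=\sum_i\mu_i$. Let $e_i$ be the standard basis vectors and $e_{ij}$ the matrix units. The action of $e_{ij}$ in a unitary representation is denoted by $E_{ij}$, so $E_{ij}^*=E_{ji}$. We embed $U(k)$ in $U(N)$ using the first $k$ coordinates.

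Throughout, $\la$ is a signature of length $N\geq 2$ with $\la_1>\la_N$, and
$$
L=N+\la_1-\la_N .
$$
A \textit{pattern} is a sequence of signatures $x=(x^{(1)},\ldots,x^{(N)}=\la)$, with $x^{(k)}$ of length $k$, such that $x^{(k+1)}_i\geq x^{(k)}_i\geq x^{(k+1)}_{i+1}$. The space $V_\la$ has an orthonormal basis $\{v_x\}$ indexed by patterns. For each $k$, the vector $v_x$ lies in the $U(k)$--isotypic subspace of type $x^{(k)}$, and
$$
E_{kk}v_x=(\vert x^{(k)}\vert-\vert x^{(k-1)}\vert)v_x .
$$
We write $A(x',x)$ for the entries of an operator $A$ in this basis.

A \textit{step} at level $k$ is a pair $s=(s^-,s^+)$ of signatures of length $k$, where $s^+$ is obtained from $s^-$ by adding $1$ to a single coordinate, say the $p$--th. Set
$$
z_s=s^-_p-p+1,\qquad r_s=d_{s^+}/d_{s^-}.
$$
Distinct steps with the same $s^-$ have distinct values of $z_s$, and so do distinct steps with the same $s^+$. By Pieri's rule, $V_\mu\otimes\C^k=\bigoplus_{s:\,s^-=\mu}V_{s^+}$. Comparing eigenvalues of the quadratic Casimir element shows that the self--adjoint operator
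\begin{equation}\label{PP}
X=\sum_{i,j\leq k}E_{ji}\otimes e_{ij}\quad\text{acts on the summand $V_{s^+}$ as the scalar $z_s$.}
\end{equation}

In particular, the eigenvalues of $\sum_{i,j\leq N}E_{ji}\otimes e_{ij}$ on $V_\la\otimes\C^N$ are among the numbers $\la_p-p+1$. The same computation for the dual of $\C^N$ shows that the eigenvalues of $\sum_{i,j\leq N}E_{ij}\otimes e_{ij}$ are among the numbers $\la_p-p+N$. After subtracting scalars, both operators have operator norm at most $L$. Subtracting scalars does not change the off--diagonal blocks, so for $k<n\leq N$ and $\psi_1,\ldots,\psi_k\in V_\la$,
\begin{equation}\label{Block}
\sum_{j=k+1}^n\Big\Vert\sum_{i=1}^kE_{ij}\psi_i\Big\Vert^2\leq L^2\sum_{i=1}^k\Vert\psi_i\Vert^2,
\quad\text{and likewise with $E_{ij}^*$ in place of $E_{ij}$.}
\end{equation}
As a special case, the entries of $E_{k,k+1}$ have modulus at most $L$.

For each step $s$ at level $k$, fix an isometric intertwiner $\iota_s:V_{s^+}\to V_{s^-}\otimes\C^k$. Define $C^s_i:V_{s^-}\to V_{s^+}$ by $C_i^sv=\iota_s^*(v\otimes e_i)$. Then $\gamma C^s_i\gamma^{-1}=\sum_{i'}\gamma_{i'i}C^s_{i'}$ for $\gamma\in U(k)$. By Schur's lemma, with the constant in the second identity found by taking traces,
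\begin{equation}\label{CG}
\sum_iC^s_iC_i^{t*}=\delta_{st}\,\Id\quad\text{if }s^-=t^-,\qquad
\sum_iC^{s*}_iC_i^{t}=\delta_{st}\,r_s\,\Id\quad\text{if }s^+=t^+ .
\end{equation}

Decompose $V_\la=\bigoplus_\mu V_\mu\otimes M_\mu$ under $U(k)$, where the $M_\mu$ are multiplicity spaces. Suppose that operators $A_1,\ldots,A_k$ on $V_\la$ satisfy $\gamma A_i\gamma^{-1}=\sum_{i'}\gamma_{i'i}A_{i'}$ for $\gamma\in U(k)$. Then $v\otimes e_i\mapsto A_iv$ is an intertwiner, so there are unique maps $A^s:M_{s^-}\to M_{s^+}$ with
\begin{equation}\label{WE}
A_i=\sum_sC^s_i\otimes A^s .
\end{equation}
This is the Wigner--Eckart theorem.

Finally, let $u$ be uniform on the unit sphere of $\C^l$. Its fourth moments give, for any vectors $Z_{pq}$ in a Hilbert space,
\begin{equation}\label{Sphere}
\mathbb{E}\,\Big\Vert\sum_{p,q}u_p\bar u_qZ_{pq}\Big\Vert^2=\frac{1}{l(l+1)}\Big(\sum_{p,q}\Vert Z_{pq}\Vert^2+\Big\Vert\sum_pZ_{pp}\Big\Vert^2\Big).
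\end{equation}

\subsection{Non--commutative probability}
Our non--commutative probability space is $\cA=\mathrm{End}(V_\la)$, with the normalized trace as its state. It is a quotient of $U(\gl_N)$. The group $U(N)$ acts on $\cA$ by conjugation, and this action is unitary. An element has \textit{weight zero} if it is fixed by the diagonal matrices of $U(N)$.

For a closed subgroup $K\subset U(N)$, the map
$$
A\mapsto\int_K\gamma A\gamma^{-1}\,d\gamma
$$
is unital and completely positive, so it is a non--commutative Markov operator. It is also the orthogonal projection onto the elements fixed by $K$.

An \textit{adjoint family of rank $n$}, where $2\leq n\leq N$, is a linear map $\Xi:\gl_n\to\cA$ with $\Xi(\Id)=0$ and $\gamma\Xi(y)\gamma^{-1}=\Xi(\gamma y\gamma^{-1})$ for all $\gamma\in U(n)$. Write $\Xi_{ij}=\Xi(e_{ij})$. Differentiation and Schur's lemma give
\begin{equation}\label{Adjoint}
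[E_{pq},\Xi_{ij}]=\Xi([e_{pq},e_{ij}]),\qquad \Vert\Xi(y)\Vert=\sigma\Vert y\Vert\ \text{ whenever }\Tr\,y=0,
\end{equation}
for all indices up to $n$ and some constant $\sigma\geq0$. We call $\sigma$ the \textit{size} of $\Xi$. For instance, $\Xi_{ij}=E_{ij}-\delta_{ij}\vert\la\vert/N$ is an adjoint family of rank $N$.

\section{Non--commutative random walk on $\mathrm{End}(V_\la)$}
Let $P_n$ be the Markov operator of the subgroup $U(n)$. Take independent Haar distributed $\gamma_n\in U(n)$ and set
$$
j_n(A)=(\gamma_1\cdots\gamma_n)A(\gamma_1\cdots\gamma_n)^{-1}.
$$
Each $j_n$ is an algebra morphism, and the expectation of $j_n(A)$ given $\gamma_1,\ldots,\gamma_{n-1}$ is $j_{n-1}(P_nA)$. So $(j_n)$ is a non--commutative random walk with transition operators $P_n$. We also need the Markov operator $Q_k$ of the copy of $U(2)$ acting on the coordinates $k,k+1$.

Fix $f\in\cA$ of weight zero with $\Tr f=0$. For $2\leq n\leq N$, define the increment
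$$
f_n=P_{n-1}f-P_nf=g_n+h_n .
$$
Here $g_n$ is the projection of $f_n$ onto the $U(n)$--isotypic component of the adjoint representation $\mathfrak{sl}_n$, and $h_n$ is the remainder. Put
$$
G=\Big(\sum_n\Vert g_n\Vert^2\Big)^{1/2},\qquad H=\Big(\sum_n\Vert h_n\Vert^2\Big)^{1/2}.
$$

\begin{theorem}\label{Walk}
(1) We have $\Vert f\Vert^2=G^2+H^2$. Moreover $\langle f,g_n\rangle=\Vert g_n\Vert^2$ and $\langle f,h_n\rangle=\Vert h_n\Vert^2$.

(2) For each $n$ there is an adjoint family $\Xi$ of rank $n$, whose size satisfies $\sigma^2\leq2\Vert g_n\Vert^2$, such that
$$
g_n=\sum_{k=1}^{n-1}\frac kn\,[E_{k+1,k},\Xi_{k,k+1}].
$$

(3) For each $n$, $\Vert Q_{n-1}h_n\Vert^2\leq\frac13\Vert h_n\Vert^2$.

(4) The remainders satisfy
$$
H\leq 4G+6\Big(\sum_{k=1}^{N-1}\Vert f-Q_kf\Vert^2\Big)^{1/2}.
$$
\end{theorem}
\begin{proof}
(1) The $P_n$ form a decreasing sequence of orthogonal projections. Since $f$ has weight zero, $P_1f=f$. By Schur's lemma $P_Nf$ is a scalar, and it vanishes because $\Tr f=0$. So $f$ is the orthogonal sum of the $f_n$. The isotypic projections of $U(n)$ commute with $P_{n-1}$ and $P_n$. Hence $g_n$ and $h_n$ are mutually orthogonal, and each is the image of $f$ under an orthogonal projection. All three identities follow.

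(2) The isotypic component containing $g_n$ has the form $\mathfrak{sl}_n\otimes\mathcal{M}$. The vectors of $\mathfrak{sl}_n$ fixed by $U(n-1)$ are the multiples of $e_{nn}-\frac1n\Id$. Thus $g_n=(e_{nn}-\frac1n\Id)\otimes w$ for some $w\in\mathcal M$. Define $\Xi(y)=(y-\frac{\Tr y}{n}\Id)\otimes w$. Then $g_n=\Xi_{nn}$, and $\Vert g_n\Vert^2=(1-\frac1n)\sigma^2\geq\frac12\sigma^2$. By \eqref{Adjoint},
$$
\sum_{k=1}^{n-1}k\,[E_{k+1,k},\Xi_{k,k+1}]=\sum_{k=1}^{n-1}k\,(\Xi_{k+1,k+1}-\Xi_{kk})=n\,\Xi_{nn}-\Xi(\Id)=ng_n .
$$

(3) The diagonal matrices normalize $U(n-1)$ and $U(n)$, so $f_n$ has weight zero. It is therefore fixed by $U(n-1)\times U(1)$. By the branching rule, an irreducible representation of $U(n)$ contains such a vector only if its signature is $(d,0,\ldots,0,-d)$, and then the vector is unique up to a scalar. The value $d=0$ does not occur in $f_n$ because $P_nf_n=0$, and $d=1$ is the adjoint representation. So $h_n$ is an orthogonal sum of components $\varphi_d$ with $d\geq2$.

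The matrix coefficient of $\varphi_d$ is the zonal spherical function of complex projective space \cite[Chapter 11]{VK}:
$$
\langle\varphi_d,\gamma\varphi_d\gamma^{-1}\rangle=\Vert\varphi_d\Vert^2\,{}_2F_1\big(-d,\,d+n-1;\,n-1;\,1-\vert\gamma_{nn}\vert^2\big),\qquad\gamma\in U(n).
$$
If $\gamma$ is Haar distributed in the $U(2)$ acting on the coordinates $n-1,n$, then $\vert\gamma_{nn}\vert^2$ is uniform on $[0,1]$. For $n\geq3$, integrating term by term gives
$$
\Vert Q_{n-1}\varphi_d\Vert^2=\frac{n-2}{(d+1)(d+n-2)}\Big(1-{}_2F_1(-d-1,\,d+n-2;\,n-2;\,1)\Big)\Vert\varphi_d\Vert^2 .
$$
By the Chu--Vandermonde identity, the last ${}_2F_1$ equals $(-d)_{d+1}/(n-2)_{d+1}=0$. Hence $\Vert Q_{n-1}\varphi_d\Vert^2\leq\Vert\varphi_d\Vert^2/(d+1)$. Since $Q_{n-1}$ preserves the isotypic components of $U(n)$, we can sum over $d\geq2$. For $n=2$ we have $Q_1=P_2$, so $Q_1h_2=0$.

(4) By (1),
$$
\Vert h_n\Vert^2=\langle f-Q_{n-1}f,h_n\rangle+\langle f,Q_{n-1}h_n\rangle .
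$$
The last term vanishes for $n=2$. For $n\geq3$, the element $Q_{n-1}h_n$ is fixed by $U(n-2)$, so in that term $f$ can be replaced by
$$
P_{n-2}f=f_{n-1}+h_n+g_n+P_nf .
$$
The summands $g_n$ and $P_nf$ lie in other isotypic components than $Q_{n-1}h_n$, so they do not contribute. Also, $f_{n-1}$ is orthogonal to $h_n$. Setting $f_1=0$ and using (3), we get for all $n\geq 2$
$$
\Vert h_n\Vert\leq\Vert f-Q_{n-1}f\Vert+\Big(\frac{\Vert f_{n-1}\Vert^2+\Vert h_n\Vert^2}{3}\Big)^{1/2}.
$$
Now take the $\ell^2$ norm in $n$. The last term contributes at most
$$
\Big(\frac{G^2+2H^2}{3}\Big)^{1/2}\leq\frac23G+\frac56H .
$$
Rearranging proves (4).
\end{proof}

\section{Connections to the classical dynamics}
We now relate the operators of the previous section to tilings, starting with a precise definition of the Markov chain.

\subsection{Flips of a random surface}
Given a pattern $x$, place particles at the points $(x^{(k)}_i-i+1,k)$. These are the positions of the lozenges of one type in a tiling of a trapezoid with $N$ rows, with teeth along the top side at the positions $\la_i-i+1$. This is a bijection between patterns and tilings (see \cite{Go}). Adding or removing a cube changes one entry of the pattern by $1$.

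If $N=a+b$ and $\la=(c^a,0^b)$, the only entries that can vary are the $x_i^{(k)}$ with $1\leq i\leq a$ and $0\leq k-i<b$. They form a plane partition in an $a\times b\times c$ box, that is, a tiling of the hexagon with sides $a,b,c$. In this case $L=a+b+c$.

Write $x\nearrow_kx'$ if the pattern $x'$ is obtained from $x$ by adding $1$ to one entry of $x^{(k)}$. The Glauber dynamics jumps from $x$ to $x'$, and from $x'$ to $x$, at rate $1$. It is reversible for the uniform measure. For a function $f$ on patterns, let
$$
\cE_k(f)=\sum_{x\nearrow_kx'}\vert f(x')-f(x)\vert^2,\qquad\cE(f)=\sum_{k=1}^{N-1}\cE_k(f).
$$
The relaxation time $\trel$ is the smallest constant such that
\begin{equation}\label{Poincare}
\sum_x\vert f(x)\vert^2\leq\trel\,\cE(f)\qquad\text{whenever }\sum_xf(x)=0 .
\end{equation}

\subsection{Restriction to the Gelfand--Tsetlin subalgebra}
The Gelfand--Tsetlin subalgebra is generated by the centres of $U(\gl_1),\ldots,U(\gl_N)$. Its image in $\cA$ consists of the operators that are diagonal in the basis $\{v_x\}$. We identify a function $f$ on patterns with the operator $v_x\mapsto f(x)v_x$. This operator has weight zero, and the left side of \eqref{Poincare} is $\Vert f\Vert^2$.

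For $A\in\cA$, define
$$
\cW_k(A)=\sum_{x\nearrow_kx'}\vert E_{k,k+1}(x',x)\vert^2\,\vert A(x',x)\vert^2 .
$$

\begin{proposition}\label{Restriction}
Let $f$ be a function on patterns.

(1) $P_nf$ is the conditional expectation of $f$ given $x^{(n)},\ldots,x^{(N)}$.

(2) $E_{k,k+1}(x',x)=0$ unless $x\nearrow_kx'$.

(3) For every $A\in\cA$, we have $\vert\langle f,[E_{k+1,k},A]\rangle\vert^2\leq\cE_k(f)\,\cW_k(A)$.

(4) $\Vert f-Q_kf\Vert^2\leq L^2\cE_k(f)$.
\end{proposition}

\begin{example}
If $\la=(1^a,0^b)$, then $V_\la=\bigwedge^a\C^N$ and every weight $\vert E_{k,k+1}(x',x)\vert^2$ in $\cW_k$ equals $1$. The dynamics is the symmetric exclusion process on $N$ sites.
\end{example}

\begin{example}
If $\la=(c,0)$, a pattern is an integer $0\leq x\leq c$, and the weights are $(x+1)(c-x)$. So weights of order $L^2$ do occur.
\end{example}

\begin{proof}
(1) The vectors $v_x$ with given rows $x^{(n)},\ldots,x^{(N)}$ span an irreducible representation of $U(n)$, and $f$ preserves this subspace. By Schur's lemma, $P_nf$ acts there as the normalized trace of $f$.

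(2) The operator $E_{k,k+1}$ commutes with $U(n)$ for $n<k$, and comes from $\gl_n$ for $n>k$. So it preserves every row other than $x^{(k)}$. Applying \eqref{WE} to $A_i=E_{i,k+1}$ shows that it changes $x^{(k)}$ by a step.

(3) We have $\langle f,[E_{k+1,k},A]\rangle=\langle[E_{k,k+1},f],A\rangle$, and
\begin{equation}\label{Gradient}
[E_{k,k+1},f](x',x)=E_{k,k+1}(x',x)\,\big(f(x)-f(x')\big).
\end{equation}
Now use (2) and the Cauchy--Schwarz inequality.

(4) Decompose $f$ under the $U(2)$ acting on the coordinates $k,k+1$. Since $f$ has weight zero, only signatures $(d,-d)$ occur, and $Q_kf$ is the component with $d=0$. On a vector of weight zero, the raising operator multiplies the squared norm by $d(d+1)$. Hence $\Vert f-Q_kf\Vert^2\leq\Vert[E_{k,k+1},f]\Vert^2$. By \eqref{Gradient} and \eqref{Block}, this is at most $L^2\cE_k(f)$.
\end{proof}

\section{Relaxation Time}
Recall that the previous upper bounds were $L^{2+o(1)}$ for the hexagon \cite{AT} and $L^{4}$, up to logarithms, for general domains \cite{CMST}. Our main result is the following.

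\begin{theorem}\label{Main}
For every $N\geq2$ and every signature $\la$ with $\la_1>\la_N$, the Glauber dynamics on patterns with top row $\la$ satisfies
$$
\frac{N(N+1)}{12}\leq\trel\leq4\cdot10^4\,(N+\la_1-\la_N)^2 .
$$
For all $a,b,c\geq1$, the Glauber dynamics on lozenge tilings of the hexagon with sides $a,b,c$ satisfies
$$
\frac{(a+b+c)^2}{27}\leq\trel\leq4\cdot10^4\,(a+b+c)^2 .
$$
\end{theorem}

In particular, $\trel$ is of order $N^2$ whenever $\la_1-\la_N=O(N)$. This is the case for the dilates of any fixed trapezoidal polygon.

\begin{example}
For $\la=(c,0)$ the chain is the simple random walk on $c+1$ sites, with spectral gap $2-2\cos\frac{\pi}{c+1}$. So the quadratic dependence on $\la_1-\la_N$ in the upper bound is also necessary.
\end{example}

By Theorem \ref{Walk} and Proposition \ref{Restriction}, the upper bound reduces to estimating $\cW_k(\Xi_{k,k+1})$ for an adjoint family of size $\sigma$. The obvious estimate $L^2\sigma^2$ only leads to $\trel=O(N^2L^2)$. To improve it, we start with some traces.

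For a step $s$ at level $k$, consider the arrays
$$
\alpha_s=(C^{s*}_{i'}C^s_i)_{i,i'\leq k},\qquad\beta_s=(C^s_iC^{s*}_{i'})_{i,i'\leq k}.
$$
The entries of $\alpha_s$ act on $V_{s^-}$, and those of $\beta_s$ act on $V_{s^+}$.

\begin{proposition}\label{Traces}
(1) If $s^-=t^-$, then $\langle\alpha_s,\alpha_t\rangle=\delta_{st}\,d_{s^+}$. If $s^+=t^+$, then $\langle\beta_s,\beta_t\rangle=\delta_{st}\,r_sd_{s^+}$.

(2) If $t^+=s^-$, then $z_s\neq z_t$ and
$$
\langle\alpha_s,\beta_t\rangle=\frac{d_{s^+}}{z_s-z_t}.
$$

(3) For every step,
$$
\Vert C_k^{s*}C_k^s\Vert^2=\Vert C_k^sC_k^{s*}\Vert^2=\frac{(1+r_s)\,d_{s^+}}{k(k+1)}.
$$
\end{proposition}
\begin{proof}
(1) The two inner products are
$$
\sum_{i,i'}\Tr(C_i^{s*}C^s_{i'}C^{t*}_{i'}C^t_i)\quad\text{and}\quad\sum_{i,i'}\Tr(C^s_{i'}C^{s*}_iC^t_iC^{t*}_{i'}).
$$
Apply \eqref{CG} to the two middle factors, and use $\sum_i\Vert C^s_i\Vert^2=d_{s^+}$.

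(2) Consider the isometry $I=(\iota_t\otimes\Id)\iota_s$ from $V_{s^+}$ to $V_{t^-}\otimes\C^k\otimes\C^k$. Explicitly,
$$
Iv=\sum_{i,i'}C^{t*}_{i'}C_i^{s*}v\otimes e_{i'}\otimes e_i .
$$
Let $S$ exchange the two copies of $\C^k$. Then $I^*SI=\sum_{i,i'}C^s_{i'}C^t_iC^{t*}_{i'}C^{s*}_i$, and the trace of this operator is $\langle\alpha_s,\beta_t\rangle$.

Let $X_1$ be the operator \eqref{PP} for $V_{t^-}$, acting on the first two tensor factors. Let $X_2$ be the same operator for the representation $V_{t^-}\otimes\C^k$, acting on all three. Then $X_1I=z_tI$ and $X_2I=z_sI$. Since $\sum_{i,j}e_{ji}\otimes e_{ij}=S$, we have $X_2=SX_1S+S$, and so
$$
X_2S-SX_1=\Id .
$$
Multiplying by $I^*$ on the left and $I$ on the right gives $(z_s-z_t)I^*SI=\Id$. Take the trace.

(3) The first equality is cyclicity of the trace. Conjugation by a Haar distributed element of $U(k)$ preserves norms, and it replaces $C_k^s$ by $\sum_iu_iC_i^s$ with $u$ uniform on the sphere. By \eqref{Sphere} and \eqref{CG},
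$$
k(k+1)\Vert C_k^{s*}C_k^s\Vert^2=\Vert\alpha_s\Vert^2+r_s^2d_{s^-}=(1+r_s)d_{s^+}.\qedhere
$$
\end{proof}

Now fix an adjoint family $\Xi$ of rank $n$ and size $\sigma$. Fix $1\leq k<n$ and put $l=n-k$. From here on, the indices range over $1\leq i,i'\leq k<j,j'\leq n$, and all steps are at level $k$. By \eqref{WE},
$$
E_{ij}=\sum_sC_i^s\otimes F^s_j,\qquad\Xi_{ij}=\sum_sC^s_i\otimes Y^s_j
$$
for certain maps $F^s_j,Y^s_j:M_{s^-}\to M_{s^+}$. Define
$$
m_s=d_{s^+}\sum_j\Vert Y_j^s\Vert^2,\qquad m=\sum_sm_s=\sum_{i,j}\Vert\Xi_{ij}\Vert^2=kl\sigma^2 .
$$

The maps $F_j^s$ satisfy the operator inequalities
\begin{equation}\label{Reduced}
\sum_jF_j^{s*}F^s_j\leq L^2,\qquad\sum_jF_j^sF_j^{s*}\leq L^2/r_s .
\end{equation}
For the first, take unit vectors $v\in V_{s^+}$, $w\in M_{s^-}$ and use \eqref{Block} with $\psi_i=C^{s*}_iv\otimes w$. Here $\sum_i\Vert\psi_i\Vert^2=1$, and the $s^+$--component of $\sum_iE_{ij}\psi_i$ is $v\otimes F^s_jw$. For the second, take unit vectors $v\in V_{s^-}$, $w\in M_{s^+}$ and $\psi_i=C_i^sv\otimes w$. Now $\sum_i\Vert\psi_i\Vert^2=r_s$, and the $s^-$--component of $\sum_iE_{ij}^*\psi_i$ is $r_s\,v\otimes F_j^{s*}w$.

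Introduce the arrays
$$
\sfa_s=(F^{s*}_{j'}Y_j^s)_{j,j'},\qquad\sfb_s=(Y^s_jF^{s*}_{j'})_{j,j'},\qquad\sA_s=\alpha_s\otimes\sfa_s,\qquad\sB_s=\beta_s\otimes\sfb_s .
$$
We regard $\sA_s$ and $\sB_s$ as arrays of elements of $\cA$, indexed by $(i,i',j,j')$. They are supported on the diagonal blocks $s^-$ and $s^+$, respectively. By Proposition \ref{Traces}(1), the $\sA_s$ are mutually orthogonal, and so are the $\sB_s$. The same proposition and \eqref{Reduced} give
\begin{equation}\label{Trivial}
\Vert\sA_s\Vert^2=d_{s^+}\Vert\sfa_s\Vert^2\leq\frac{L^2m_s}{r_s},\qquad\Vert\sB_s\Vert^2=r_sd_{s^+}\Vert\sfb_s\Vert^2\leq r_sL^2m_s .
\end{equation}
The ratios $r_s$ can be far from $1$. The next proposition removes them after summation over $s$.

\begin{proposition}\label{Sum}
We have $\displaystyle\sum_s\big(\Vert\sA_s\Vert^2+\Vert\sB_s\Vert^2\big)\leq100L^2m$.
\end{proposition}
\begin{proof}
The $(i,i',j,j')$ entry of $\sum_s\sA_s-\sum_s\sB_s$ is the block--diagonal part of
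$$
E_{i'j'}^*\Xi_{ij}-\Xi_{ij}E_{i'j'}^*=\Xi(\delta_{ii'}e_{j'j}-\delta_{jj'}e_{ii'}).
$$
By \eqref{Adjoint}, the right side has squared norm $(\delta_{ii'}+\delta_{jj'})\sigma^2$. Summing over the indices,
$$
\Big\Vert\sum_s\sA_s-\sum_s\sB_s\Big\Vert^2\leq(kl^2+k^2l)\sigma^2=nm\leq L^2m .
$$

Separate the terms for which \eqref{Trivial} is poor, by setting
$$
\sA=\sum_{s:\,r_s<1/9}\sA_s,\qquad\sB=\sum_{t:\,r_t>9}\sB_t .
$$
By \eqref{Trivial} and orthogonality, each of $\sum_s\sA_s-\sA$ and $\sum_s\sB_s-\sB$ has squared norm at most $9L^2m$. Therefore
\begin{equation}\label{Close}
\Vert\sA-\sB\Vert\leq7L\sqrt m .
\end{equation}

Next we show that $\sA$ and $\sB$ are nearly orthogonal. The inner product $\langle\sA_s,\sB_t\rangle$ vanishes unless $s^-=t^+$. Fix a signature $\mu$. Let $s$ run over the steps in $\sA$ with $s^-=\mu$, and let $t$ run over the steps in $\sB$ with $t^+=\mu$. By Proposition \ref{Traces}(2),
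$$
\sum_{s,t}\langle\sA_s,\sB_t\rangle=d_\mu\sum_{s,t}\frac{\langle r_s\sfa_s,\sfb_t\rangle}{z_s-z_t}.
$$
The $z_s$ are distinct integers, and so are the $z_t$. Hilbert's inequality states that the matrix with entries $1/(z-z')$ for $z\neq z'$, and zeros on the diagonal, has norm $\pi$ on $\ell^2(\Z)$. The norm is the same for sequences with values in a Hilbert space. So the modulus of the last sum is at most
$$
\pi\Big(\sum_sd_\mu r_s^2\Vert\sfa_s\Vert^2\Big)^{1/2}\Big(\sum_td_\mu\Vert\sfb_t\Vert^2\Big)^{1/2}
=\pi\Big(\sum_sr_s\Vert\sA_s\Vert^2\Big)^{1/2}\Big(\sum_t\frac{\Vert\sB_t\Vert^2}{r_t}\Big)^{1/2}.
$$
Here $r_s<1/9$ and $r_t>9$. Summing over $\mu$ with the Cauchy--Schwarz inequality gives $\vert\langle\sA,\sB\rangle\vert\leq\frac\pi9\Vert\sA\Vert\Vert\sB\Vert$. Together with \eqref{Close}, this yields
$$
\Big(1-\frac\pi9\Big)\big(\Vert\sA\Vert^2+\Vert\sB\Vert^2\big)\leq\Vert\sA-\sB\Vert^2\leq49L^2m .
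$$
Hence $\Vert\sA\Vert^2+\Vert\sB\Vert^2\leq82L^2m$. The remaining terms contribute at most $18L^2m$.
\end{proof}

We can now gain a factor $k(n-k)$ over the obvious estimate.

\begin{proposition}\label{Key}
For every adjoint family $\Xi$ of rank $n$ and size $\sigma$, and every $1\leq k<n$,
$$
\cW_k(\Xi_{k,k+1})\leq\frac{202\,L^2\sigma^2}{k(n-k)}.
$$
\end{proposition}
\begin{proof}
Let $w_s$ be the contribution to $\cW_k(\Xi_{k,k+1})$ from the pairs $x\nearrow_kx'$ whose $k$--th rows form the step $s$. Let $E^s=C^s_k\otimes F^s_{k+1}$ and $\Xi^s=C^s_k\otimes Y^s_{k+1}$ be the corresponding blocks of $E_{k,k+1}$ and $\Xi_{k,k+1}$. By Proposition \ref{Restriction}(2), the matrix $E^s$ has at most one non--zero entry in each row and each column. So for each of these pairs,
$$
\overline{E_{k,k+1}(x',x)}\;\Xi_{k,k+1}(x',x)=(E^{s*}\Xi^s)(x,x)=(\Xi^sE^{s*})(x',x').
$$
Given $s$, either of $x,x'$ determines the other. Thus $w_s$ is bounded both by $\Vert E^{s*}\Xi^s\Vert^2$ and by $\Vert\Xi^sE^{s*}\Vert^2$. By Proposition \ref{Traces}(3),
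\begin{equation}\label{Min}
w_s\leq\frac{(1+r_s)d_{s^+}}{k^2}\min\Big(\Vert F^{s*}_{k+1}Y^s_{k+1}\Vert^2,\ \Vert Y^s_{k+1}F^{s*}_{k+1}\Vert^2\Big).
\end{equation}

The group $U(l)$ acting on the coordinates $k+1,\ldots,n$ commutes with $U(k)$, so it acts unitarily on each $M_\mu$. Conjugation by an element $\gamma$ of this group replaces $F^s_{k+1}$ and $Y^s_{k+1}$ by $\sum_ju_jF^s_j$ and $\sum_ju_jY_j^s$, with the same coefficients $u_j=\bar\gamma_{j,k+1}$. Averaging over $\gamma$ with \eqref{Sphere}, and then using \eqref{Reduced},
\begin{align*}
l^2\Vert F^{s*}_{k+1}Y^s_{k+1}\Vert^2&\leq\Vert\sfa_s\Vert^2+\Big\Vert\sum_jF_j^{s*}Y_j^s\Big\Vert^2\leq\Vert\sfa_s\Vert^2+L^2\sum_j\Vert Y_j^s\Vert^2,\\
l^2\Vert Y^s_{k+1}F^{s*}_{k+1}\Vert^2&\leq\Vert\sfb_s\Vert^2+\Big\Vert\sum_jY_j^sF_j^{s*}\Big\Vert^2\leq\Vert\sfb_s\Vert^2+\frac{L^2}{r_s}\sum_j\Vert Y_j^s\Vert^2 .
\end{align*}
If $r_s\leq1$, insert the first line into \eqref{Min} and use $1+r_s\leq2$. If $r_s>1$, insert the second line and use $1+r_s\leq2r_s$. In both cases,
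$$
w_s\leq\frac{2}{k^2l^2}\big(\Vert\sA_s\Vert^2+\Vert\sB_s\Vert^2+L^2m_s\big).
$$
Sum over $s$, using Proposition \ref{Sum} and $m=kl\sigma^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We start with the upper bound. Let $f$ be a function on patterns with sum zero, and let $g_n,G,H$ be as in Theorem \ref{Walk}. Parts (1) and (2) of that theorem, followed by Proposition \ref{Restriction}(3) and Proposition \ref{Key}, give
$$
\Vert g_n\Vert^2=\sum_{k<n}\frac kn\langle f,[E_{k+1,k},\Xi_{k,k+1}]\rangle\leq\sum_{k<n}\frac kn\,\cE_k(f)^{1/2}\Big(\frac{404\,L^2\Vert g_n\Vert^2}{k(n-k)}\Big)^{1/2}.
$$
That is,
$$
\Vert g_n\Vert\leq\sqrt{404}\,L\sum_{k<n}K(n,k)\,\cE_k(f)^{1/2},\qquad K(n,k)=\frac{\sqrt k}{n\sqrt{n-k}} .
$$
The kernel satisfies
$$
\sum_{k<n}\frac{K(n,k)}{\sqrt k}\leq\frac2{\sqrt n},\qquad\sum_{n>k}\frac{K(n,k)}{\sqrt n}\leq\sqrt k\int_0^\infty\frac{dy}{(k+y)^{3/2}\sqrt y}=\frac{2}{\sqrt k}.
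$$
By Schur's test it has norm at most $2$ on $\ell^2$, so $G\leq41L\,\cE(f)^{1/2}$. Theorem \ref{Walk}(4) and Proposition \ref{Restriction}(4) then give $H\leq170L\,\cE(f)^{1/2}$. Therefore
$$
\Vert f\Vert^2=G^2+H^2\leq4\cdot10^4L^2\,\cE(f),
$$
which is the upper bound.

For the lower bound, let $\Xi_{pq}=E_{pq}-\delta_{pq}\vert\la\vert/N$. Its size $\sigma$ is positive because $\la_1>\la_N$. Take
$$
f=\sum_{p=1}^N\Big(\frac{N+1}{2}-p\Big)\Xi_{pp}.
$$
This operator is diagonal and has trace zero. It differs by a constant from the volume $\sum_k\vert x^{(k)}\vert$, so $\cE_k(f)$ is the number of pairs $x\nearrow_kx'$. By \eqref{Adjoint}, $\Vert f\Vert^2=\sigma^2N(N^2-1)/12$.

Given all the other rows, the entries of $x^{(k)}$ are independent and uniform on intervals. An entry whose interval has $q$ points has variance $(q^2-1)/12$. It can be raised with probability $(q-1)/q$, which is at most twice this variance. Since $E_{kk}-E_{k+1,k+1}$ equals $2\vert x^{(k)}\vert$ plus a function of the other rows,
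$$
\cE_k(f)\leq2\sum_x\mathrm{Var}\big(\vert x^{(k)}\vert\ \big\vert\ \text{other rows}\big)\leq\tfrac12\Vert E_{kk}-E_{k+1,k+1}\Vert^2=\sigma^2 .
$$
Thus $\cE(f)\leq(N-1)\sigma^2$, and $\trel\geq N(N+1)/12$.

For the hexagon, the dynamics is unchanged by permuting the sides, so we may assume that $c$ is the smallest. Apply the two bounds to $\la=(c^a,0^b)$, for which $L=a+b+c$ and $N\geq\frac23L$.
\end{proof}

In the language of \cite{RK}, the form $\cE$ is the quadratic form of the quantum dimer Hamiltonian on the part of the honeycomb lattice dual to the domain. Theorem \ref{Main} says that on a hexagon of size $L$ its energy gap is of order $L^{-2}$, so the dynamical exponent is $2$ with no logarithmic correction. The theorem does not determine the order of the worst--case mixing time, which is conjectured to be $L^2\log L$ \cite{CMT}. Nor does it cover domains other than trapezoids and hexagons, since the proof needs the tilings to index a basis of an irreducible representation.

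\end{document}
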